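\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\VN}{\mathrm{VN}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Embeddings into hyperfinite $L_p$-spaces]{Isomorphic embeddings into hyperfinite $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, among semifinite von Neumann algebras, injectivity is determined by the Banach space isomorphism class of the noncommutative $L_p$-space, for each $1\le p<\infty$ with $p\neq2$. In particular, the $L_p$-space of a free group factor is not isomorphic to that of the hyperfinite $\mathrm{II}_1$ factor. For $p>2$ there is not even an isomorphic embedding. As a consequence, the reduced $C^*$-algebra of a discrete group is isomorphic as a Banach space to a nuclear $C^*$-algebra if and only if the group is amenable.
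\end{abstract}

\maketitle

\section*{Introduction}

Since the work of Connes \cite{Connes}, the basic division in the theory of von Neumann algebras has been between the injective (equivalently, hyperfinite) algebras and the others. The standard examples on the two sides are the hyperfinite $\mathrm{II}_1$ factor $R$ and the free group factors $\VN(\F_n)$, $n\ge2$. Every von Neumann algebra $M$ comes with a scale of Banach spaces $L_p(M)$, and one may ask whether these spaces know on which side $M$ lies. Up to isometry they do, because for $p\ne2$ the norm of $L_p(M)$ determines the Jordan structure of $M$ \cite{Yeadon,Sherman}.

Isomorphisms retain much less. Haagerup, Rosenthal and Sukochev \cite{HRS} found that, for $1\le p<2$, the infinite dimensional hyperfinite semifinite algebras with separable predual produce only thirteen Banach spaces $L_p(M)$. They also showed that $L_p(\VN(\F_n))$ does not depend on $n$. This classification leaves a well-known problem (see \cite{HRS,PX,JNRX} for the background):
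\begin{center}
\emph{For $1\le p<\infty$, $p\neq2$, is $L_p(\VN(\F_n))$ isomorphic to $L_p(R)$?}
\end{center}
More generally, can a non-injective algebra have the same $L_p$-space as an injective one?

For $p=\infty$ this does happen: Pisier \cite{Seemingly} proved that $\VN(\F_n)$ is isomorphic to $B(\ell_2)$ as a Banach space. For $p=1$, completely bounded isomorphisms do preserve injectivity \cite{CS,OH}, but the proof depends on the matrix norms. Algebras of higher rank lattices can sometimes be told apart from injective ones through approximation properties. Lafforgue and de la Salle \cite{LdlS} did so in the operator space category, Lai and Liu \cite{LL} recently found the exact range of $p$ in which this works for $\mathrm{SL}_3(\mathbb Z)$, and $C^*_r(\mathrm{SL}_3(\mathbb Z))$ is now known to fail the Banach approximation property \cite{SL3}. These invariants say nothing about free groups. For $1<p<\infty$ the space $L_p(\VN(\F_n))$ has the completely bounded approximation property and, like $L_p(R)$, is paved by uniformly complemented finite dimensional Schatten classes \cite{JR,JNRX}. To our knowledge the problem has remained open for every $p\neq2$.

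Our purpose is to solve it. Let $M$ be semifinite and let $N$ be injective, of any type. We prove that \emph{$M$ is injective as soon as $L_p(M)$ embeds isomorphically into $L_p(N)$ for some $2<p<\infty$, or embeds as a complemented subspace for some $1\le p<2$} (Theorems \ref{thm:main} and \ref{thm:predual} and Corollary \ref{cor:dual}). The case $p=1$ has a consequence for $C^*$-algebras. Kirchberg \cite{Kirchberg} showed that all separable nuclear $C^*$-algebras which are not of type I are isomorphic as Banach spaces. We show that $C^*_r(\F_n)$ is isomorphic to no nuclear $C^*$-algebra.

One ingredient has a parallel in the work of Ch\'avez-Dom\'inguez, Dimant and Galicer \cite{CDG} on operator $p$-compact mappings. There, Grothendieck's description of a compact set by a single sequence becomes a factorization through a two-sided multiplication
$$M(a,b):x\mapsto a\,x\,b,\qquad a,b\in S_{2p},$$
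so that one pair $(a,b)$ controls a whole set. Similar multiplications appear here in an arbitrary von Neumann algebra, with $p/2$ in the role of $p$. The sets controlled by $M(a,b)$ are then no longer compact, but on them a weak kind of convergence still implies convergence in norm. Injectivity of $N$ gives only this weak convergence, whereas an isomorphic embedding can only be contradicted in norm. The multiplication mappings take us from one to the other.

The other ingredient is a random walk on the unitary group of $M$. In the commutative case, Johnson, Maurey, Schechtman and Tzafriri \cite{JMST} studied embeddings of $L_p$, $p>2$, by averaging square functions to obtain a positive operator on $L_{p/2}$. Invariant averages are not available for a non-injective algebra, so we use stationary ones, in the manner of Furstenberg's boundary theory \cite{Furstenberg} (see \cite{DP} for $\mathrm{II}_1$ factors). Martingale convergence and a theorem of Goldstein \cite{Goldstein} then produce a representation of a corner of $M$ far along the walk. We play this representation against the injectivity of $N$ by means of Haagerup's criterion \cite{Haagerup-inj}. The passage to $p=1$ uses the change of density of Junge and Parcet \cite{JP}.

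Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:mult} deals with sets controlled by multiplication mappings. In Section \ref{sec:stationary} we define stationary mappings and prove the decay estimate on which everything rests. Section \ref{sec:embeddings} treats $1<p<\infty$, and Section \ref{sec:preduals} treats preduals and $C^*$-algebras. Two cases that our method does not reach are stated as questions at the end.

\section{Preliminaries}\label{sec:prelim}

We write $B_X$ for the closed unit ball of a Banach space $X$, and $p'$ for the conjugate exponent of $p$. Unless another range is indicated,
$$2<p<\infty,\qquad q=p/2 .$$
We use twice over that reflexive spaces are well behaved: bounded sequences have weak limits along ultrafilters, and uniformly bounded martingales converge in norm, almost surely and in mean \cite{DU}.

For a von Neumann algebra $N$, the spaces $L_p(N)$ are those of Haagerup, and $\tr$ is the canonical functional on $L_1(N)=N_*$. We refer to \cite{Terp,PX}. When $N$ is semifinite these are the usual tracial spaces. We identify $L_p(eNe)$ with $eL_p(N)e$ for a projection $e$. There is an isometry $x\mapsto x^{\op}$ from $L_p(N)$ onto $L_p(N^{\op})$ which preserves adjoints and reverses products.

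Positive elements $h,k\in L_1(N)$ have complex powers, which depend holomorphically on the exponent and satisfy H\"older's inequality. For real $t$, $h^{it}k^{-it}$ is a contraction in $N$. If $d$ is the density of a faithful normal state, $K\mapsto d^{it}Kd^{-it}$ is an automorphism of $N$. The square root is continuous from $L_q(N)_+$ to $L_p(N)_+$ \cite{Ricard}. The three lines theorem gives, as in \cite{Kosaki},
\begin{equation}\label{eq:interp}
\n{aW}_q\le\n{a^{p-1}W}_1^{\theta}\,\n{W}_p^{1-\theta},\qquad \theta=\frac1{p-1},
\end{equation}
for $a\in L_p(N)_+$ and $W\in L_p(N)$.

For a countable family $(x_j)$ in $L_p(N)$ with $\sum\n{x_j}_p^2<\infty$, put
$$\n{(x_j)}_c=\Big\|\sum_j x_j^*x_j\Big\|_q^{1/2},\qquad \n{(x_j)}_r=\Big\|\sum_j x_jx_j^*\Big\|_q^{1/2},$$
and let $\n{(x_j)}_{rc}$ be the larger of the two. The noncommutative Khintchine inequality \cite{LP,PX,HJX} provides $\kappa\geq1$, depending only on $p$, such that
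$$\n{(x_j)}_{rc}\le\Big(\E\Big\|\sum_j\varepsilon_jx_j\Big\|_p^2\Big)^{1/2}\le\kappa\n{(x_j)}_{rc}$$
for independent signs $\varepsilon_j$. Hence, if $T:L_p(M)\to L_p(N)$ is linear and $\n{x}_p\le\n{Tx}_p\le C\n{x}_p$, then
\begin{equation}\label{eq:khintchine}
\kappa^{-1}\n{(x_j)}_{rc}\le\n{(Tx_j)}_{rc}\le\kappa C\n{(x_j)}_{rc}.
\end{equation}

A von Neumann algebra $N$ is injective if and only if it is \emph{semidiscrete}: its identity is a pointwise weak$^*$ limit of compositions $N\to M_l\to N$ of unital completely positive mappings (see \cite[Chapter 9]{BO}). Injectivity passes to corners, opposite algebras, direct sums, tensor products with $B(\ell_2)$, and weak closures of increasing unions of subalgebras or of corners. Type I algebras are injective. It follows that a non-injective semifinite algebra has a finite corner which contains a non-injective subalgebra of type $\mathrm{II}_1$ with separable predual and a faithful normal tracial state. The $L_p$-space of this subalgebra is complemented in that of the original algebra, for $1\le p<\infty$.

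We need two facts from \cite[Section 2]{Haagerup-inj}. First, if $P$ is finite and not injective, there are a nonzero central projection $z\in P$ and unitaries $v_1,\dots,v_l$ of $zP$ such that
\begin{equation}\label{eq:haagerup}
\Big\|\sum_{j=1}^l v_j\otimes\overline{v_j}\Big\|_{\min}<l .
\end{equation}
Second, for Hilbert space operators $a_j,b_j$,
\begin{equation}\label{eq:CS}
\Big\|\sum_j a_j\otimes b_j\Big\|_{\min}\le\Big\|\sum_j a_j\otimes\overline{a_j}\Big\|_{\min}^{1/2}\Big\|\sum_j b_j\otimes\overline{b_j}\Big\|_{\min}^{1/2}.
\end{equation}

Finally, we recall Goldstein's description of orthogonal forms \cite{Goldstein}, in the version of Haagerup and Laustsen \cite{HL}.

\begin{theorem}\label{thm:goldstein}
Let $V$ be a bounded bilinear form on a $C^*$-algebra $A$ such that $V(a,b)=0$ whenever $a,b$ are self-adjoint and $ab=0$. Then there are $f,g\in A^*$ with $V(x,x')=f(xx')+g(x'x)$ for all $x,x'\in A$.
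\end{theorem}

\section{Sets controlled by multiplication mappings}\label{sec:mult}

For $a,b\in L_p(N)=L_{2q}(N)$, consider
$$M(a,b):N\to L_q(N),\qquad K\mapsto aKb .$$
When $N=B(\ell_2)$ these are the multiplications through which the completely right $q$-nuclear mappings of \cite{CDG} factor, here acting between different Schatten classes. In that case $M(a,b)(B_N)$ is a compact subset of $S_q$. In general it is not compact, and we isolate the part of compactness that survives.

Such sets will come to us from positive matrices, through the following standard observation.

\begin{lemma}\label{lem:block}
If $\begin{pmatrix}D&\phi\\ \phi^*&D'\end{pmatrix}$ is a positive element of $L_q(M_2(N))$, then $\phi\in M(D^{1/2},D'^{1/2})(B_N)$.
\end{lemma}

\begin{proof}
Let $V_1,V_2$ be the rows of the square root of the matrix. Then $V_1V_1^*=D$, $V_2V_2^*=D'$ and $V_1V_2^*=\phi$. By polar decomposition, $V_1=D^{1/2}w_1$ and $V_2=D'^{1/2}w_2$, where $w_1,w_2$ are contractive rows with entries in $N$. So $\phi=D^{1/2}w_1w_2^*D'^{1/2}$.
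\end{proof}

On a compact set, weak convergence and norm convergence agree. Here is the substitute, stated for random variables because that is how it will be applied.

\begin{proposition}\label{prop:mult}
Let $a_m$ and $\phi_m$, $m\ge1$, be countably valued random variables with values in $B_{L_p(N)}\cap L_p(N)_+$ and $L_q(N)$, respectively, and let $b\in B_{L_p(N)}$. Assume that
\begin{enumerate}
\item[(i)] $\phi_m\in M(a_m,b)(B_N)$ for each $m$;
\item[(ii)] $(a_m)$ converges in norm almost surely;
\item[(iii)] $\E\n{f\phi_m}_1\to0$ for every $f\in L_{q'}(N)$.
\end{enumerate}
Then $\E\n{\phi_m}_q\to0$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. The limit of $(a_m)$ is separably valued. So there are positive $c_1,\dots,c_J\in B_{L_p(N)}$ such that, with probability greater than $1-\varepsilon$, the limit lies in the union of the open balls of radius $\varepsilon$ centered at the $c_j$. The same is then true of $a_m$ for all large $m$.

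Suppose that $\n{a_m-c_j}_p<\varepsilon$, and write $\phi_m=a_mW$ with $\n{W}_p\le1$. The element $f_j=c_j^{p-2}$ belongs to $B_{L_{q'}(N)}$. By \eqref{eq:interp} and H\"older's inequality,
$$\n{\phi_m}_q\le\varepsilon+\n{c_jW}_q\le\varepsilon+\n{f_jc_jW}_1^\theta\le\varepsilon+\big(\varepsilon+\n{f_j\phi_m}_1\big)^\theta .$$
Since $\n{\phi_m}_q\le1$ always, concavity gives, for large $m$,
$$\E\n{\phi_m}_q\le2\varepsilon+\Big(\varepsilon+\sum_{j=1}^J\E\n{f_j\phi_m}_1\Big)^\theta .$$
Let $m\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Stationary mappings}\label{sec:stationary}

In this section $P$ is a von Neumann algebra with separable predual and a faithful normal tracial state, and $N$ is a $\sigma$-finite injective von Neumann algebra. We fix a countable group $G$ of unitaries of $P$ which is $\n{\cdot}_p$-dense in the unitary group, and a probability measure $\mu$ on $G$ with $\mu(w)>0$ for all $w\in G$. Let $\mu^n$ be the $n$-th convolution power, and put
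$$\nu_n=\frac1n\sum_{j=1}^n\mu^j,\qquad \rho=\Big\|\sum_{w\in G}\mu(w)\,w\otimes\overline w\Big\|_{\min}.$$
Observe that $\mu*\nu_n=\nu_n*\mu$ differs from $\nu_n$ by at most $2/n$ in $\ell_1(G)$, and that
\begin{equation}\label{eq:power}
\Big\|\sum_{u\in G}\mu^m(u)\,u\otimes\overline u\Big\|_{\min}\le\rho^m .
\end{equation}
We denote by $w_1,w_2,\dots$ independent random variables with law $\mu$. Sesquilinear mappings are conjugate linear in the first variable. All the sums over $G$ below are averages of uniformly bounded terms, so they commute with limits along nets and ultrafilters.

\begin{definition}
Let $X$ be a Banach space. A bounded sesquilinear mapping $\psi:L_p(P)\times L_p(P)\to X$ is \emph{stationary} if
$$\sum_{w\in G}\mu(w)\,\psi(wx,wx')=\psi(x,x')\qquad(x,x'\in L_p(P)).$$
A bounded linear mapping $U:L_p(P)\to L_p(N)$ is \emph{stationary} if $(x,x')\mapsto U(x)^*U(x')\in L_q(N)$ is.
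\end{definition}

Stationarity is invariance on average. The next two results show that it becomes true invariance once both variables are multiplied on the right by a long random product. We begin with scalar forms.

\begin{lemma}\label{lem:scalar}
Let $B$ be a stationary scalar form such that $B(v,v)=B(1,1)$ for every unitary $v\in P$. Then $B(vx,vx')=B(x,x')$ for every unitary $v\in P$ and all $x,x'\in P$.
\end{lemma}

\begin{proof}
Let $a,b\in P$ be self-adjoint with $ab=0$. For real $s,t$ put $\alpha=e^{isa}-1$ and $\beta=e^{itb}-1$. The elements $1$, $1+\alpha$, $1+\beta$ and $1+\alpha+\beta$ are all unitary, so the hypothesis yields
$$B(\alpha,\beta)+B(\beta,\alpha)=0 .$$
The coefficients of $st$ and of $s^2t$ in this identity give
$$B(a,b)+B(b,a)=0,\qquad B(a^2,b)-B(b,a^2)=0 .$$
The first equation also holds with $a^2$ in place of $a$, and so $B(a^2,b)=0$. Applying this to $a_+^{1/2}$ and $a_-^{1/2}$ we get $B(a,b)=0$.

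Theorem \ref{thm:goldstein}, applied to $V(x,x')=B(x^*,x')$, now provides $f,g\in P^*$ with
$$B(x,x')=f(x^*x')+g(x'x^*).$$
For fixed $x$, the functional $B(x,\cdot)$ is $\n{\cdot}_p$-continuous and hence normal. We may therefore replace $f$ and $g$ by their normal parts.

Let $\Lambda(y)=\sum_w\mu(w)wyw^*$. Stationarity with $x=1$ says that $g\circ\Lambda=g$. The mapping $\Lambda$ is a contraction on $L_2(P)$. By strict convexity its fixed vectors commute with $G$, so they are the central ones. By the mean ergodic theorem, the Ces\`aro means of $\Lambda^n(y)$ converge in $L_2(P)$ to the center-valued trace of $y$. For $y\in P$ they are bounded, so they also converge weak$^*$. Thus $g$ factors through the center-valued trace, and $g(vyv^*)=g(y)$ for every unitary $v$. The conclusion follows.
\end{proof}

\begin{proposition}\label{prop:invariance}
Let $\psi$ be a stationary sesquilinear mapping with values in a reflexive space $X$. For every unitary $v\in P$ and all $x,x'\in P$,
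$$\lim_{n\to\infty}\sum_{y\in G}\mu^n(y)\n{\psi(vxy,vx'y)-\psi(xy,x'y)}=0 .$$
\end{proposition}

\begin{proof}
Let $y_n=w_n\cdots w_1$. By stationarity $\psi(y_n,y_n)$ is a uniformly bounded martingale, so its increments tend to zero in mean. The variable $w_{n+1}$ is independent of $y_n$ and takes each value $v\in G$ with positive probability. Therefore
\begin{equation}\label{eq:diag}
\lim_{n\to\infty}\sum_y\mu^n(y)\n{\psi(vy,vy)-\psi(y,y)}=0
\end{equation}
for $v\in G$. By density, \eqref{eq:diag} holds for every unitary $v\in P$.

Suppose that the statement fails for some $v,x,x'$. Then there are $\varepsilon>0$, functionals $\xi_y\in B_{X^*}$ ($y\in G$) and a free ultrafilter $\mathcal V$ on $\mathbb N$ such that the form
$$B(z,z')=\lim_{n\to\mathcal V}\sum_y\mu^n(y)\,\xi_y\big(\psi(zy,z'y)\big)$$
satisfies $|B(vx,vx')-B(x,x')|\ge\varepsilon$. This form is bounded on $L_p(P)\times L_p(P)$ and stationary. By \eqref{eq:diag} it takes the same value at all pairs $(u,u)$ with $u$ unitary. This contradicts Lemma \ref{lem:scalar}.
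\end{proof}

Exact invariance in the limit gives a representation of $P$, and hence an estimate in the minimal tensor norm.

\begin{lemma}\label{lem:hilbert}
Let $U:L_p(P)\to L_p(N)$ be a stationary contraction and let $1/s=1/2-1/p$. Let $\beta:M_l\to N$ be unital and completely positive, and let $k_u\in B_{M_l}$ and $Y_y\in B_{L_s(N)}$ for $u,y\in G$. Then, for every $m\geq1$,
$$\limsup_{n\to\infty}\ \sum_y\mu^n(y)\Big\|\sum_u\mu^m(u)\,U(uy)\,Y_y\,\beta(k_u)\Big\|_2^2\le\rho^m .$$
\end{lemma}

\begin{proof}
Choose a free ultrafilter $\mathcal V$ along which the upper limit is attained. On the algebraic tensor product $P\otimes N$ define linear mappings $J_y(x\otimes K)=U(xy)Y_yK\in L_2(N)$ and the semi-inner product
$$\langle\xi,\xi'\rangle=\lim_{n\to\mathcal V}\sum_y\mu^n(y)\tr\big(J_y(\xi)^*J_y(\xi')\big).$$
Let $H$ be the associated Hilbert space. The vector $\xi_0=1\otimes1$ has norm at most $1$. Right multiplication on the second factor defines a representation $\pi_N$ of $N^{\op}$ on $H$.

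With $\psi(x,x')=U(x)^*U(x')$ we have
$$\tr\big(J_y(x\otimes K)^*J_y(x'\otimes K')\big)=\tr\big(K^*Y_y^*\,\psi(xy,x'y)\,Y_yK'\big),$$
and $2/s+1/q=1$. So H\"older's inequality and Proposition \ref{prop:invariance} show that left multiplication on the first factor by any unitary of $P$ preserves $\langle\cdot,\cdot\rangle$. Since the unitaries span $P$, left multiplication defines a $*$-representation $\pi_P$ of $P$ on $H$. It commutes with $\pi_N$.

The upper limit in the statement equals
$$\Big\|\sum_u\mu^m(u)\,\pi_P(u)\,\pi_N(\beta(k_u))\,\xi_0\Big\|_H^2 .$$
The mapping $x\otimes k\mapsto\pi_P(x)\pi_N(\beta(k))$ is a product of unital completely positive mappings with commuting ranges. It is therefore contractive on $P\otimes M_l^{\op}$, which has only one $C^*$-norm. By \eqref{eq:CS} and \eqref{eq:power},
$$\Big\|\sum_u\mu^m(u)\,u\otimes k_u^{\op}\Big\|_{\min}\le\rho^{m/2},$$
which finishes the proof.
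\end{proof}

So far we have looked at products $U(x)^*U(x')$. We now turn to products in the opposite order. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ for the rest of the paper.

\begin{definition}
For bounded linear mappings $U,U':L_p(P)\to L_p(N)$ and $x,x'\in P$, we put
$$[U,U'](x,x')=\lim_{n\to\mathcal U}\sum_{y\in G}\nu_n(y)\,U(xy)\,U'(x'y)^*,$$
where the limit is taken in the weak topology of $L_q(N)$.
\end{definition}

The adjoint of $[U,U'](x,x')$ is $[U',U](x',x)$. Since $\mu*\nu_n-\nu_n\to0$ in $\ell_1(G)$, we also have
\begin{equation}\label{eq:right}
\sum_{w\in G}\mu(w)\,[U,U'](xw,x'w)=[U,U'](x,x').
\end{equation}
The bracket belongs to $L_q(N)$ itself and not merely to an ultrapower of it. This allows us to use the injectivity of $N$, which enters the paper only in the next proof.

\begin{proposition}\label{prop:weak}
There is $c>0$, depending only on $p$, with the following property. Let $U,U':L_p(P)\to L_p(N)$ be contractions, with $U$ stationary. Then, for $u'\in G$, $f\in L_{q'}(N)$ and $m\geq1$,
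$$\sum_{u\in G}\mu^m(u)\n{f\,[U,U'](u,u')}_1\le\rho^{cm}\n{f}_{q'} .$$
\end{proposition}

\begin{proof}
By polar decomposition, approximation and homogeneity, we may take $f=d^{1/q'}$, where $d$ is the density of a faithful normal state. By duality we have to prove that
\begin{equation}\label{eq:goal}
\Big|\sum_u\mu^m(u)\tr\big([U,U'](u,u')\,K_u\,d^{1/q'}\big)\Big|\le\rho^{cm}
\end{equation}
for every family $(K_u)_{u\in G}$ in $B_N$. Each summand is weak$^*$ continuous in $K_u$, and $N$ is semidiscrete. So it suffices to treat $K_u=\beta(k_u)$, with $\beta:M_l\to N$ unital completely positive and $k_u\in B_{M_l}$.

Write the polar decomposition $U'(u'y)^*=v_yh_y^{1/p}$, where $h_y\in L_1(N)_+$ and $\tr h_y\le1$. On the strip $0<\re\zeta<1/p'$ define
$$F_n(\zeta)=\sum_y\mu^n(y)\sum_u\mu^m(u)\tr\big(U(uy)\,v_yh_y^{\zeta}\,K_u\,d^{1/p'-\zeta}\big).$$
These functions are holomorphic and bounded by $1$. Since $1/p'-1/p=1/q'$, the left side of \eqref{eq:goal} is the modulus of a limit of Ces\`aro means of $F_n(1/p)$. It is thus at most $\limsup_n|F_n(1/p)|$.

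Let $1/s=1/2-1/p$, so that $1/p'-1/s=1/2$. For $\zeta=1/s+it$ we have
$$v_yh_y^\zeta\,K_u\,d^{1/p'-\zeta}=Y_y\,\beta_t(k_u)\,d^{1/2},$$
where $Y_y=v_yh_y^{1/s}h_y^{it}d^{-it}\in B_{L_s(N)}$ and $\beta_t=d^{it}\beta(\cdot)d^{-it}$ is unital completely positive. The Cauchy--Schwarz inequality and Lemma \ref{lem:hilbert} give
$$\limsup_n|F_n(1/s+it)|\le\rho^{m/2}\qquad\text{for each }t\in\mathbb R .$$

Pass to a subsequence along which $|F_n(1/p)|$ tends to its upper limit and $F_n$ converges locally uniformly, say to $F$. Then $|F|\le1$ on the strip, and $|F|\le\rho^{m/2}$ on the line $\re\zeta=1/s$. This line and the point $1/p$ are both interior to the strip. By the three lines theorem, $|F(1/p)|\le\rho^{cm}$ for some $c>0$ depending only on $p$.
\end{proof}

The multiplication mappings of Section \ref{sec:mult} turn this into decay in norm.

\begin{theorem}\label{thm:decay}
Assume that $\rho<1$. Let $U,U':L_p(P)\to L_p(N)$ be bounded, with $U$ stationary. Then, for each $u'\in G$,
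$$\lim_{m\to\infty}\sum_{u\in G}\mu^m(u)\n{[U,U'](u,u')}_q=0 .$$
\end{theorem}

\begin{proof}
We may assume that $U$ and $U'$ are contractions. Let $u_m=w_1\cdots w_m$ and put
$$D_m=[U,U](u_m,u_m),\qquad\phi_m=[U,U'](u_m,u'),\qquad D'=[U',U'](u',u').$$
The matrix $\begin{pmatrix}D_m&\phi_m\\ \phi_m^*&D'\end{pmatrix}$ is a weak limit of positive matrices, so it is positive. By Lemma \ref{lem:block},
$$\phi_m\in M(D_m^{1/2},D'^{1/2})(B_N).$$
By \eqref{eq:right}, $(D_m)$ is a martingale with values in $B_{L_q(N)}$. It converges almost surely in norm, and so does $(D_m^{1/2})$ in $L_p(N)$. By Proposition \ref{prop:weak}, $\E\n{f\phi_m}_1\to0$ for every $f\in L_{q'}(N)$. Now apply Proposition \ref{prop:mult}.
\end{proof}

\section{Isomorphic embeddings}\label{sec:embeddings}

We first show that any isomorphic embedding can be traded for a stationary one, with control of the distortion. Keep $P$, $G$, $\mu$ and $N$ as in Section \ref{sec:stationary}. Let $M=M_k\otimes P$ with the normalized trace, and let $E_P$ be the trace-preserving conditional expectation onto $P=1\otimes P$.

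\begin{proposition}\label{prop:stationarize}
Let $T:L_p(M)\to L_p(N)$ be linear with $\n{x}_p\le\n{Tx}_p\le C\n{x}_p$, and put $C_1=\sqrt2\,\kappa^2C$. There are a $\sigma$-finite injective algebra $\widetilde N$ and a linear mapping $U:L_p(M)\to L_p(\widetilde N)$ such that:
\begin{enumerate}
\item[(i)] $\n{x}_p\le\n{Ux}_p\le C_1\n{x}_p$ for $x\in L_p(M)$;
\item[(ii)] whenever $\sum_j\n{x_j}_p^2<\infty$,
$$\n{(Ux_j)}_c^2\le C_1^2\max\Big\{\Big\|\sum_jx_j^*x_j\Big\|_q,\ \Big\|E_P\Big(\sum_jx_jx_j^*\Big)\Big\|_q\Big\};$$
\item[(iii)] for each $e\in M_k$, the mapping $x\mapsto U(e\otimes x)$ is stationary on $L_p(P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N_1=N\oplus N^{\op}$ and $T_1x=Tx\oplus(Tx)^{\op}\in L_p(N_1)$. The number $\n{(T_1z_j)}_c^2$ lies between $\n{(Tz_j)}_{rc}^2$ and twice that quantity. By \eqref{eq:khintchine},
\begin{equation}\label{eq:T1}
\n{(z_j)}_{rc}^2\le\kappa^2\n{(T_1z_j)}_c^2\le C_1^2\n{(z_j)}_{rc}^2 .
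\end{equation}
Let $\Sigma\subset M_k$ be the finite group of signed permutation matrices. The average of $(h\otimes1)z(h\otimes1)^*$ over $h\in\Sigma$ is $E_P(z)$. For a probability measure $\nu$ on $G$ define
$$\psi_\nu(x,x')=\frac{\kappa^2}{|\Sigma|}\sum_{h\in\Sigma}\sum_{w\in G}\nu(w)\,T_1\big((h\otimes w)x\big)^*\,T_1\big((h\otimes w)x'\big).$$
Apply \eqref{eq:T1} to the family of all $(\nu(w)/|\Sigma|)^{1/2}(h\otimes w)x_j$. The square of its column norm is $\|\sum_jx_j^*x_j\|_q$, and the square of its row norm is at most $\|E_P(\sum_jx_jx_j^*)\|_q$. Hence
\begin{equation}\label{eq:psi}
\Big\|\sum_jx_j^*x_j\Big\|_q\le\Big\|\sum_j\psi_\nu(x_j,x_j)\Big\|_q\le C_1^2\max\Big\{\Big\|\sum_jx_j^*x_j\Big\|_q,\Big\|E_P\Big(\sum_jx_jx_j^*\Big)\Big\|_q\Big\}.
\end{equation}

Let $\psi(x,x')$ be the weak limit of $\psi_{\nu_n}(x,x')$ along $\mathcal U$ in $L_q(N_1)$. For a fixed family $(x_j)$, the elements $\sum_j\psi_\nu(x_j,x_j)$ form a convex set as $\nu$ varies. The weak closure and the norm closure of this set coincide, so \emph{both} inequalities in \eqref{eq:psi} hold for $\psi$. Moreover, $\nu_n*\mu-\nu_n\to0$ gives
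$$\sum_w\mu(w)\,\psi\big((1\otimes w)x,(1\otimes w)x'\big)=\psi(x,x').$$

It remains to factor $\psi$. Put $\widetilde N=N_1\,\overline\otimes\,B(\ell_2)$ and take a dense sequence $(z_i)$ in $B_{L_p(M)}$. The series
$$Q=\sum_{i,j}2^{-i-j}\,\psi(z_i,z_j)\otimes e_{ij}$$
converges absolutely in $L_q(\widetilde N)$. Its finite corners are weak limits of positive matrices, so $Q\geq0$. Define $Uz_i=2^iQ^{1/2}(1\otimes e_{i1})$. Then $(Uz_i)^*Uz_j=\psi(z_i,z_j)\otimes e_{11}$. This identity shows that $U$ extends to a well-defined bounded linear mapping on $L_p(M)$, with $(Ux)^*Ux'=\psi(x,x')\otimes e_{11}$ for all $x,x'$. Properties (i)--(iii) are now the properties of $\psi$ obtained above.
\end{proof}

We come to the main result. The embedding will be tested on a projection of trace $1/k$ in $M_k\otimes P$ whose off-diagonal entries are made of long random products. By Theorem \ref{thm:decay} these entries are invisible in an injective algebra, and what is left has norm of order $1/k$ instead of $k^{-1/q}$.

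\begin{theorem}\label{thm:main}
Let $2<p<\infty$, let $M$ be a semifinite von Neumann algebra and let $N$ be an injective von Neumann algebra. If $L_p(M)$ is isomorphic to a subspace of $L_p(N)$, then $M$ is injective.
\end{theorem}

\begin{proof}
Suppose that $M$ is not injective. As explained in Section \ref{sec:prelim}, we may assume that $M$ is of type $\mathrm{II}_1$, with separable predual and a faithful normal tracial state. Let $T:L_p(M)\to L_p(N)$ satisfy $\n{x}_p\le\n{Tx}_p\le C\n{x}_p$. The range of $T$ is separable, so after passing to a corner we may assume that $N$ is $\sigma$-finite. Let $C_1=\sqrt2\,\kappa^2C$. Since $q>1$, there are an integer $k$ and $\delta>0$ with
\begin{equation}\label{eq:k}
\frac{\kappa^2C_1^2}{k}+k\delta<\kappa^{-2}k^{-1/q}.
\end{equation}

Write $M=M_k\otimes P$. The algebra $P$ is not injective, so \eqref{eq:haagerup} holds for some unitaries $v_1,\dots,v_l$ of a central summand $zP$. Replace $P$ by $zP$, renormalize the trace and rescale $T$; this does not change $C$. Choose $G$ and $\mu$ as in Section \ref{sec:stationary}, with $v_1,\dots,v_l\in G$. The measure $\mu$ dominates a positive multiple of $\sum_j\delta_{v_j}$, and therefore $\rho<1$.

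Let $U:L_p(M)\to L_p(\widetilde N)$ be given by Proposition \ref{prop:stationarize}. For $1\le i,b\le k$, the mapping $U_{ib}(x)=U(e_{ib}\otimes x)$ is stationary on $L_p(P)$. Put $u_1=1$ and choose $u_2,\dots,u_k\in G$ successively so that
\begin{equation}\label{eq:offdiag}
\n{[U_{ib},U_{jb}](u_i,u_j)}_q\le\delta\qquad(j<i,\ 1\le b\le k).
\end{equation}
This is possible: by Theorem \ref{thm:decay}, once $u_1,\dots,u_{i-1}$ are fixed, the sum over $j$ and $b$ of these norms has $\mu^m$-average in $u_i$ tending to zero. Taking adjoints, \eqref{eq:offdiag} holds for all $i\neq j$.

Define
$$x_b=\frac1k\sum_{i=1}^ke_{ib}\otimes u_i\qquad(1\le b\le k).$$
Then
$$\sum_bx_b^*x_b=\frac1k\,1,\qquad\sum_bx_bx_b^*=\frac1k\sum_{i,j}e_{ij}\otimes u_iu_j^*=:e .$$
The element $e$ is a projection with $E_P(e)=\frac1k1$, so $\n{e}_q=k^{-1/q}$. For a probability measure $\nu$ on $G$ put
$$S(\nu)=\sum_b\sum_{y\in G}\nu(y)\,U(x_by)\,U(x_by)^*,$$
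and let $S$ be the weak limit of $S(\nu_n)$ along $\mathcal U$. We estimate $\n{S}_q$ from both sides.

For the lower bound, consider the family $\mathbf x=(\nu(y)^{1/2}x_by)_{b,y}$. Its column sum is $\frac1k1$ and its row sum is $e$. By \eqref{eq:khintchine} and Proposition \ref{prop:stationarize},
$$\n{U\mathbf x}_{rc}^2\ge\kappa^{-2}k^{-1/q},\qquad\n{U\mathbf x}_c^2\le\frac{C_1^2}{k}<\kappa^{-2}k^{-1/q}.$$
So the row norm is the large one, that is, $\n{S(\nu)}_q\ge\kappa^{-2}k^{-1/q}$. The elements $S(\nu)$ form a convex set, and $S$ is in its weak closure, hence in its norm closure. Thus
\begin{equation}\label{eq:lower}
\n{S}_q\ge\kappa^{-2}k^{-1/q}.
\end{equation}

For the upper bound, expand
$$S=\frac1{k^2}\sum_{b}\sum_{i,j}[U_{ib},U_{jb}](u_i,u_j).$$
By \eqref{eq:offdiag}, the terms with $i\ne j$ contribute at most $k\delta$ in norm. The terms with $i=j$ add up to the weak limit of the row sums of the images under $U$ of the families
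$$\big(k^{-1}\nu_n(y)^{1/2}\,e_{ib}\otimes u_iy\big)_{i,b,y}.$$
Each of these families has row sum and column sum equal to $\frac1k1$. By \eqref{eq:khintchine}, the terms with $i=j$ therefore contribute at most $\kappa^2C_1^2/k$. So $\n{S}_q\le\kappa^2C_1^2/k+k\delta$, which contradicts \eqref{eq:k} and \eqref{eq:lower}.
\end{proof}

Taking adjoints, we obtain the corresponding statement below $2$.

\begin{corollary}\label{cor:dual}
Let $1<p<2$, let $M$ be semifinite and let $N$ be injective. If $L_p(M)$ is isomorphic to a quotient of $L_p(N)$, in particular to a complemented subspace, then $M$ is injective.
\end{corollary}

\section{Preduals and $C^*$-algebras}\label{sec:preduals}

The case $p=1$ cannot be reached by duality, since Theorem \ref{thm:main} fails for $p=\infty$ \cite{Seemingly}. Instead we show that a complemented embedding of preduals yields an embedding of $L_4$-spaces after a change of density. Two more quoted results are needed.

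The first is the little noncommutative Grothendieck theorem in its normal form \cite{Haagerup-GT}. If $\Theta$ is a weak$^*$-to-weak continuous linear mapping from a von Neumann algebra into a Hilbert space, then there is a normal state $\varphi$ with
\begin{equation}\label{eq:GT}
\n{\Theta z}^2\le2\n{\Theta}^2\varphi(z^*z+zz^*)\qquad\text{for all }z.
\end{equation}

For the second, let $d$ be the density of a faithful normal state on $N$. For $2\le r<\infty$ let $\Delta_r(d)$ be the completion of $N$ under the norm
$$\n{z}_{\Delta_r(d)}=\max\big\{\|zd^{1/r}\|_r,\ \|d^{1/r}z\|_r\big\}.$$
Junge and Parcet \cite[Section 1]{JP} (see also \cite{RX}) proved that these spaces form a complex interpolation scale. In particular, with equivalent norms,
\begin{equation}\label{eq:JP}
[N,\Delta_2(d)]_{1/2}=\Delta_4(d).
\end{equation}

\begin{theorem}\label{thm:predual}
Let $M$ be semifinite and let $N$ be injective. If $M_*$ is isomorphic to a complemented subspace of $N_*$, then $M$ is injective.
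\end{theorem}

\begin{proof}
Suppose that $M$ is not injective. We may again assume that $M$ has separable predual and a faithful normal tracial state. There are weak$^*$ continuous linear mappings $U:M\to N$ and $V:N\to M$ with $VU=\mathrm{id}_M$. The preadjoint of $V$ has separable range, so $V(z)=V(eze)$ for some $\sigma$-finite projection $e\in N$. Replacing $N$ by $eNe$ and $U$ by $eU(\cdot)e$, we may assume that $N$ is $\sigma$-finite.

Apply \eqref{eq:GT} to $V$, viewed as a mapping into $L_2(M)$, and average the resulting state with a faithful normal one. We obtain the density $d$ of a faithful normal state such that $V$ is bounded from $\Delta_2(d)$ to $L_2(M)$. By \eqref{eq:JP}, $V$ is bounded from $\Delta_4(d)$ to $L_4(M)$.

Next apply \eqref{eq:GT} to $x\mapsto(U(x)d^{1/2},d^{1/2}U(x))\in L_2(N)\oplus L_2(N)$, and let $h\in L_1(M)$ be the density of the normal state obtained. The projections $f_\lambda=1_{[0,\lambda]}(h)$ increase to $1$, so $M_0=f_\lambda Mf_\lambda$ is not injective for some $\lambda$. On $M_0$ the state is dominated by $\lambda$ times the trace. Hence $U$ is bounded from $L_2(M_0)$ to $\Delta_2(d)$ and, by \eqref{eq:JP}, from $L_4(M_0)$ to $\Delta_4(d)$.

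Since $VU$ is the identity, $\n{x}_4$ and $\n{Ux}_{\Delta_4(d)}$ are equivalent for $x\in M_0$. So
$$x\mapsto\big(U(x)d^{1/4},\ d^{1/4}U(x)\big)$$
extends to an isomorphic embedding of $L_4(M_0)$ into $L_4(N\oplus N)$. This contradicts Theorem \ref{thm:main}.
\end{proof}

Together, Theorems \ref{thm:main} and \ref{thm:predual} and Corollary \ref{cor:dual} settle the problem from the Introduction.

\begin{corollary}\label{cor:invariant}
Let $1\le p<\infty$, $p\ne2$, and let $M$ and $N$ be semifinite von Neumann algebras such that $L_p(M)$ and $L_p(N)$ are isomorphic. Then $M$ is injective if and only if $N$ is. In particular, $L_p(\VN(\F_n))$ is not isomorphic to $L_p(R)$ for $2\le n\le\infty$.
\end{corollary}

Because $N$ is allowed to be of any type in Theorem \ref{thm:predual}, it applies to biduals of nuclear $C^*$-algebras.

\begin{corollary}\label{cor:cstar}
Let $A$ be a $C^*$-algebra which is isomorphic, as a Banach space, to a complemented subspace of a nuclear $C^*$-algebra $B$. Then $\pi_\tau(A)''$ is injective for every tracial state $\tau$ on $A$.
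\end{corollary}

\begin{proof}
The finite algebra $\pi_\tau(A)''$ is a direct summand of $A^{**}$. Its predual is therefore complemented in $A^*$, and hence isomorphic to a complemented subspace of $B^*$. The algebra $B^{**}$ is injective \cite[Chapter 9]{BO}, so Theorem \ref{thm:predual} applies.
\end{proof}

For a discrete group $\Gamma$, amenability is equivalent both to the injectivity of $\VN(\Gamma)$ and to the nuclearity of $C^*_r(\Gamma)$ \cite{BO}. We thus obtain characterizations of amenability that involve only Banach space isomorphisms.

\begin{corollary}
Let $\Gamma$ be a discrete group and let $1\le p<\infty$, $p\neq2$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\Gamma$ is amenable.
\item[(b)] $L_p(\VN(\Gamma))$ is isomorphic to a complemented subspace of $L_p(N)$ for some injective von Neumann algebra $N$.
\item[(c)] $C^*_r(\Gamma)$ is isomorphic, as a Banach space, to a nuclear $C^*$-algebra.
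\end{enumerate}
\end{corollary}

For $p=1$, condition (b) concerns the Fourier algebra $A(\Gamma)=\VN(\Gamma)_*$. So although $\VN(\F_n)$ is isomorphic to an injective algebra by Pisier's theorem, no such isomorphism is weak$^*$ continuous.

\section*{Some final questions}

We close with two cases that we have not been able to decide.

The target algebra in our results is arbitrary, but the domain is semifinite. Its trace is what keeps the row sum $e$ unchanged along the random walk in the proof of Theorem \ref{thm:main}. The results extend at once to any $M$ having a non-injective semifinite subalgebra which is the range of a faithful normal conditional expectation. We do not know how to dispense with such a subalgebra.

\begin{question}
Do Theorems \ref{thm:main} and \ref{thm:predual} hold when $M$ is of type $\mathrm{III}$?
\end{question}

A positive answer for $p=1$ would show, by the argument of Corollary \ref{cor:cstar}, that nuclearity is a Banach space invariant of $C^*$-algebras.

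For $p<2$ our arguments pass to the dual space, and so they say nothing about uncomplemented subspaces.

\begin{question}
Let $1\le p<2$. Is $L_p(\VN(\F_2))$ isomorphic to a subspace of $L_p(N)$ for some injective von Neumann algebra $N$?
\end{question}

\end{document}
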